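\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\D{\mathcal{D}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Doubly logarithmic bounds]{Doubly logarithmic bounds for multilinear Hilbert transforms without quadratic modulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a Calder\'on--Zygmund kernel on $\R^d$ and let $v_1,\dots,v_k\in\Q^d$. We show that the operator
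$$\int_{r\le|t|\le R}f_1(x+v_1\cdot t)\dots f_k(x+v_k\cdot t)K(t)\,dt$$
has norm $O((\log\log\frac Rr)^C)$, for all H\"older exponents in the open Banach range, whenever it has no quadratic modulation symmetry. This allows up to $d(d+3)/2$ arbitrary inputs; the theorem of Muscalu, Tao and Thiele stops at $2d$.

For the $k$-linear Hilbert transform itself, with any $k$, we obtain the same bound when two inputs are arbitrary and the others are bounded, with local Fourier coefficients bounded in $\ell^s$ for some $s<2$. The dependence on the $\ell^s$ norms is polylogarithmic. (The case $s=2$, which we do not reach, is that of arbitrary bounded functions.) When all inputs are periodic and of this kind, the bound is uniform in $r$ and $R$.
\end{abstract}

\maketitle

\section{Introduction}

Given $k\ge1$ and $0<r<R$, the truncated $k$-linear Hilbert transform of functions $f_1,\dots,f_k:\R\to\C$ is
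$$H_{k,r,R}(f_1,\dots,f_k)(x):=\int_{r\le|t|\le R}f_1(x+t)\dots f_k(x+kt)\,\frac{dt}t.$$
Call $(p_1,\dots,p_k;p)$ a \emph{H\"older tuple} if all its entries lie in $(1,\infty)$ and $\frac1p=\frac1{p_1}+\dots+\frac1{p_k}$. For such a tuple, the norm of $H_{k,r,R}$ from $L^{p_1}\times\dots\times L^{p_k}$ to $L^p$ is trivially at most $2\log\frac Rr$. The central problem about these operators is the following.

\begin{conjecture}\label{conj}
For every $k$ and every H\"older tuple, this norm is bounded independently of $r$ and $R$.
\end{conjecture}

The case $k=1$ is classical, and $k=2$ is due to Lacey and Thiele \cite{lt1,lt2}. For $k=3$, an $L^3\times L^3\times L^3\to L^1$ bound appears in a recent preprint of OpenAI \cite{oai}, and Hu \cite{hu} has enlarged the range of exponents. For general $k$, Tao \cite{tao} improved the trivial bound to $o(\log\frac Rr)$. Zorin-Kranich \cite{zk} extended this to the simplex Hilbert transform, and Durcik, Kova\v c and Thiele \cite{dkt} obtained $O((\log\frac Rr)^{1-c})$ with $c$ exponentially small in $k$.

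Two difficulties appear together once $k\ge3$. The operator acquires quadratic modulation symmetries, and its multiplier becomes singular on so large a subspace that the sums over frequencies can no longer be handled by absolute convergence. One can separate these difficulties by letting $t$ be a vector. Let $K\in C^1(\R^d\setminus\{0\})$ satisfy
\begin{equation}\label{kernel}
|K(t)|\le|t|^{-d},\quad|\nabla K(t)|\le|t|^{-d-1},\quad\int_{a<|t|<b}K=0\quad(0<a<b),
\end{equation}
let $v_1,\dots,v_k\in\R^d$, put $v_0:=0$, and define
$$H_{v,r,R}(f_1,\dots,f_k)(x):=\int_{r\le|t|\le R}\prod_{i=1}^kf_i(x+v_i\cdot t)\,K(t)\,dt.$$
If the $v_i$ span $\R^d$, the singular subspace of the multiplier has dimension $k-d$. Muscalu, Tao and Thiele \cite{mtt} proved boundedness, for nondegenerate $v_i$, when this dimension is less than $(k+1)/2$, that is, when $k\le2d$. The range $k>2d$ is a well-known open problem; see for instance \cite{van}. On the other hand, a quadratic modulation symmetry $f_i(y)\mapsto e^{ia_iy^2}f_i(y)$ of the associated $(k+1)$-linear form exists only when the polynomials $(x+v_i\cdot t)^2$, $0\le i\le k$, are linearly dependent. For generic $v_i$ this does not happen until $k>d(d+3)/2$.

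Our main result removes the second difficulty, at the cost of a doubly logarithmic factor.

\begin{theorem}[No quadratic modulation]\label{main}
Let $v_1,\dots,v_k\in\Q^d$, and suppose that the polynomials $(x+v_i\cdot t)^2$, $0\le i\le k$, are linearly independent. For every H\"older tuple there is a constant $C$ such that
$$\|H_{v,r,R}(f_1,\dots,f_k)\|_p\le C\Big(\log\log\frac Rr\Big)^C\prod_{i=1}^k\|f_i\|_{p_i}$$
for all $K$ obeying \eqref{kernel}, all $R\ge100r$ and all $f_i\in L^{p_i}(\R)$.
\end{theorem}

A first case beyond \cite{mtt} is $d=2$, $k=5$, where the hypothesis says that the six points $v_i$ do not lie on a conic. For general data with $k>2d$, the best earlier bound we know of is $(\log\frac Rr)^{1-c}$, which follows for odd homogeneous $K$ from \cite{dkt} and the method of rotations.

The argument also applies to $H_{k,r,R}$, provided that higher order structure is excluded through the inputs. Define
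$$\|f\|_{(s)}:=\sup_I\Big(\sum_{\xi\in|I|^{-1}\Z}\Big|\frac1{|I|}\int_If(x)e^{-2\pi i\xi x}\,dx\Big|^s\Big)^{1/s},$$
where $I$ ranges over bounded intervals. By Parseval's identity, $\|f\|_{(2)}=\|f\|_\infty$.

\begin{theorem}[The $k$-linear Hilbert transform]\label{hk}
Let $k\ge3$, let $1<s<2$, and let $(p_1,p_2;p)$ be a H\"older tuple. There is a constant $C$ such that, if $A\ge1$ and $\|f_i\|_\infty\le1$, $\|f_i\|_{(s)}\le A$ for $3\le i\le k$, then for $R\ge100r$
$$\|H_{k,r,R}(f_1,\dots,f_k)\|_p\le C\log^C\Big(A\log\frac Rr\Big)\|f_1\|_{p_1}\|f_2\|_{p_2}.$$
\end{theorem}

If no input is arbitrary, a much shorter argument gives a bound which is uniform in the truncation.

\begin{theorem}[Periodic inputs]\label{per}
Let $k\ge1$, $1<s<2$ and $A\ge2$. If $f_1,\dots,f_k$ are $1$-periodic, with $\|f_i\|_\infty\le1$ and $\|\hat f_i\|_{\ell^s(\Z)}\le A$, then for all $0<r<R$
$$\|H_{k,r,R}(f_1,\dots,f_k)\|_{L^2([0,1])}\le C_{k,s}\log^{2k}A.$$
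\end{theorem}

These results do not prove Conjecture \ref{conj}, and they give no new bound for $H_{k,r,R}$ when all the inputs are arbitrary. Remark \ref{end} identifies the step at which the method stops.

The idea of the proof is to insert the functions one at a time. We keep track of a function $\Phi(x,\eta)$, which begins as the first input times the multiplier of $K$. We alternately multiply $\Phi$ by an input $f_i(x)$ and apply a \emph{shear}, which translates the $\xi$th Fourier mode of $\Phi$ in $x$ by a multiple of $\xi$ in $\eta$. Multiplication is bounded on $L^2_x(V)$ for any norm $V$ in the $\eta$ variable, and uses only $\|f_i\|_\infty$. The shear is bounded, by Plancherel's theorem, if $V$ is translation invariant and Hilbertian. A translation invariant norm which controls a singular integral is not Hilbertian. However, if only $D$ frequencies are in play, it differs from a Hilbert norm by a power of $\log D$. A theorem of Manners \cite{man} on the true complexity problem of Gowers and Wolf \cite{gw} lets us take $D$ polynomial in the number of scales. The relevant frequencies change with position and scale, and most of the work lies in building a norm which follows them.

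Several of the tools are borrowed. Logarithmic dependence on the number of frequencies, by way of the Rademacher--Menshov argument, goes back to Bourgain \cite{bou}; see also \cite{not}. The sorting of tiles into trees comes from Fefferman \cite{fef}. The preprint \cite{oai} uses lists of structured functions which are inherited along a dyadic tree, and bounds products of nested projections with logarithmic losses. Definition \ref{sys} and Lemma \ref{seq}(ii) below are of the same kind.

\subsection{Notation}

We write $U\lesssim V$ or $U=O(V)$ when $|U|\le CV$. Here $C$ may depend on $k$, $d$, $s$, the $v_i$ and the exponents, but not on $r,R,A,K$ or the functions. We put $e(\theta):=e^{2\pi i\theta}$ and $\T:=\R/\Z$. For an interval $I$, we let $f^I$ be the $|I|$-periodic extension of $f|_I$. Its Fourier coefficients are denoted $\hat f_I(\xi)$, $\xi\in|I|^{-1}\Z$, and $\|f\|_{2,I}:=|I|^{-1/2}\|f\|_{L^2(I)}$.

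\section{Initial reductions}

Theorems \ref{main} and \ref{hk} are the cases $l=k$ and $(d,l)=(1,2)$ of the following statement.

\begin{theorem}\label{gen}
Let $1\le l\le k$ and $1<s<2$. Let $v_0=0,v_1,\dots,v_k\in\Q^d$ be distinct, with $(x+v_i\cdot t)^2$, $0\le i\le l$, linearly independent. Let $A\ge1$, and suppose that $\|f_i\|_\infty\le1$ and $\|f_i\|_{(s)}\le A$ for $l<i\le k$. Then for every H\"older tuple $(p_1,\dots,p_l;p)$ and $R\ge100r$,
$$\|H_{v,r,R}(f_1,\dots,f_k)\|_p\lesssim\log^{O(1)}\Big(A\log\frac Rr\Big)\prod_{i=1}^l\|f_i\|_{p_i}.$$
\end{theorem}

After dilating $t$ we may assume that $v_i\in\Z^d$. For $i\ne j$, the pair $(x+v_i\cdot t,x+v_j\cdot t)$ is then uniformly distributed on $\T^2$ when $(x,t)$ is uniformly distributed on $\T^{1+d}$.

We first record the single-scale input.

\begin{theorem}[Manners \cite{man}]\label{manners}
Let $\phi_1,\dots,\phi_m$ be linear forms with integer coefficients whose squares are linearly independent. There is $c>0$, depending only on the forms, such that for all large primes $P$ and all $F_i:\Z/P\Z\to\C$ bounded by $1$,
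$$\Big|\mathbb E_y\prod_iF_i(\phi_i(y))\Big|\lesssim\min_i\|F_i\|_{U^2}^c.$$
Here $y$ ranges over all vectors modulo $P$, and $\|F\|_{U^2}^4=\sum_\xi|\hat F(\xi)|^4$.
\end{theorem}

Theorem \ref{hk} needs only the case of at most three forms $x+v_it$, which follows from Parseval's identity.

\begin{lemma}[Fourier control]\label{control}
Let $\mathcal G,\mathcal W\subset\{0,\dots,k\}$ be disjoint, with $(x+v_i\cdot t)^2$, $i\in\mathcal G$, linearly independent, and let $a,b\in\mathcal G$ be distinct. Let $F_i:\T\to\C$, $i\in\mathcal G\cup\mathcal W$. Suppose that $\|F_a\|_2,\|F_b\|_2\le1$, that the other $F_i$ are bounded by $1$, and that $\|\hat F_i\|_{\ell^s}\le A$ for $i\in\mathcal W$. Then, for some fixed $c>0$ and all $\eta\in\Z^d$,
\begin{equation}\label{ctl}
\Big|\int_{\T^{1+d}}\prod_{i\in\mathcal G\cup\mathcal W}F_i(x+v_i\cdot t)\,e(\eta\cdot t)\,dx\,dt\Big|\lesssim A\|\hat F_a\|_\infty^c.
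\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\mathcal W$ is empty and that all the $F_i$ are bounded by $1$. If $\eta=0$ and the $F_i$ are trigonometric polynomials, restrict them to $P^{-1}\Z/\Z$ for a large prime $P$ and apply Theorem \ref{manners}. General $F_i$ follow by taking Fej\'er means. If $\eta$ is not in the span of the differences of the $v_i$, $i\in\mathcal G$, the integral vanishes. Otherwise $Q\eta=\sum_{i\in\mathcal G}\xi_iv_i$ for some integers $Q\ge1$ and $\xi_i$ with $\sum\xi_i=0$. Replacing $(x,t)$ by $(Qx,Qt)$ then reduces matters to the case $\eta=0$, with the functions $F_i(Qy)e(\xi_iy)$.

In general, let $\gamma\le1$ be the left side of \eqref{ctl}. We replace the $F_i$ with $i\ne a$ by characters, one at a time, so that at each step the new value of the left side is $\gtrsim(\gamma/A)^{O(1)}$. At the end the left side is at most $\|\hat F_a\|_\infty$, which proves the lemma.

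Start with $i\in\mathcal W$. The terms of the Fourier series of $F_i$ with coefficients at most $\beta$ sum to a function $G$ with $\|G\|_2^2\le\beta^{2-s}A^s$. By Cauchy--Schwarz, $G$ contributes at most $\|F_a\|_2\|F_b\|_2\|G\|_2$. There are at most $\beta^{-2}$ other terms, so a suitable choice of $\beta$ gives the required character. It can be absorbed into $F_b$ and $\eta$.

Next take $i=b$, and then the other $i\in\mathcal G\setminus\{a\}$. Here we use the dual function interchange familiar from \cite{man,pp}. The integral has the form $\int_\T F_iG$ with $|G|\le\|F_a\|_1\le1$, so $\|G\|_2\ge\gamma$. Replacing $F_i$ by $\overline G$ therefore gives a value at least $\gamma^2$. Removing the part of $F_a$ where $|F_a|>2\gamma^{-2}$ changes this by at most $\gamma^2/2$. The bounded case now gives $\|\hat G\|_\infty\gtrsim\gamma^{O(1)}$. Finally, a Fourier coefficient of $G$ is the original integral with $F_i$ replaced by a character.
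\end{proof}

We now fix parameters. Let $N\ge2+\log_2\frac Rr$ and $M\ge AN^{10}$ be the least such powers of two. Put
$$B:=M^{C_1},\qquad L:=\log B,$$
where $C_1$ is a large fixed integer to be chosen. We write $U\lessapprox V$ for $U\lesssim L^{O(1)}V$. Thus we must show that the operator norm in Theorem \ref{gen} is $\lessapprox1$.

Put $p_0:=p'$ and fix an integer $\nu_0>\max(p_0,\dots,p_l)$. By duality and multilinear interpolation \cite{jan,mtt}, it suffices to show that
$$\Big|\int f_0\,H_{v,r,R}(f_1,\dots,f_k)\Big|\lessapprox\prod_{i=0}^l|E_i|^{1/q_i}$$
whenever $|f_i|\le1_{E_i}$ for $0\le i\le l$, $\sum1/q_i=1$ and $1<q_i<\nu_0$. The hypotheses are symmetric in $0,\dots,l$, up to subtracting a common vector from the $v_i$. So we may assume that $|E_0|$ is the least of the $|E_i|$, and it is then enough to prove the bound $|E_0|^{1-1/2\nu_0}|E_1|^{1/2\nu_0}$. We may also take $K$ and the $f_i$ to be real.

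Cut the truncated kernel into its restrictions to the annuli $\ell/2<|t|\le\ell$, $\ell\in2^\Z$, and sort the scales into $O(L)$ geometric progressions of ratio $B$. It suffices to treat one progression. Adding zero pieces if necessary, we may write it as $\ell_1,\dots,\ell_N$ with $\ell_{n+1}=\ell_n/B$. Put $\lambda_n:=M\ell_n$. Let $\D_n$ be the set of dyadic intervals of length $\lambda_n$, and let $I_n(x)$ be the one containing $x$.

In the $n$th term we replace each $f_i$ by $f_i^{I_n(x)}$. This affects only those $x$ within $O(\ell_n)$ of an endpoint of $I_n(x)$. After a suitable common translation of the functions, found by averaging, the total error is $O(N|E_0|/M)$. We then convolve the $n$th piece of the kernel with a real Schwartz approximate identity of width $\ell_n/M$ whose Fourier transform has small compact support, and call the result $K_n$. The rescaled pieces have bounded variation, so each changes by $O(1/M)$ in $L^1$, and the error is again $O(N|E_0|/M)$. We have $\|K_n\|_1\lesssim1$, and the multipliers $m_n(\eta):=\int K_n(t)e(\eta\cdot t)\,dt$ satisfy
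\begin{equation}\label{mn}
m_n(0)=0,\qquad\operatorname{supp}m_n\subset\{|\eta|<M^2/\lambda_n\},\qquad\|m_n\|_{n,\mu}\lesssim_\mu1.
\end{equation}
Here $\mu\ge0$ is any integer, and $\|h\|_{n,\mu}:=\|h(\cdot/\ell_n)\|_{H^\mu(\R^d)}$ is the rescaled Sobolev norm. Set
$$U_n(x):=\int\prod_{i=1}^kf_i^{I_n(x)}(x+v_i\cdot t)\,K_n(t)\,dt.$$
Then $|U_n|\lesssim1$, and $\|U_n\|_{2,I}\lesssim\|f_1\|_{2,I}$ for $I\in\D_n$. By H\"older's inequality, Theorem \ref{gen} will follow from the bounds
\begin{equation}\label{goal}
Z_\nu:=\sup_{\eps_n\in[-1,1]}\int\Big(\sum_{n=1}^N\eps_nU_n\Big)^{2\nu}\lessapprox\|f_1\|_2^2\qquad(1\le\nu\le\nu_0).
\end{equation}

We need two norms on sequences $(a_n)_{n=1}^N$ in a Hilbert space. With $J$ ranging over the dyadic subintervals of $\{1,\dots,N\}$, put
$$\|a\|_X^2:=\inf\Big\{\sum_J\|a_J\|^2:a_n=\sum_{J\ni n}a_J\Big\},\qquad\|b\|_Y^2:=\sum_J\Big\|\sum_{n\in J}b_n\Big\|^2.$$
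These are Hilbert norms, dual to each other. For sequences in $L^2(\R)$, their squares may be computed pointwise in $x$ and then integrated.

\begin{lemma}\label{seq}\leavevmode
\begin{enumerate}
\item[(i)] We have $\|a\|_X\le\|a\|_{\ell^2}\le\|a\|_Y\lesssim N^{1/2}\|a\|_{\ell^2}$ and $\sup_n\|a_n\|\lessapprox\|a\|_X$. If $b$ has $O(L)$ nonzero terms, then $\|b\|_Y\lessapprox\|b\|_{\ell^2}$.
\item[(ii)] If $P_n$ is an increasing sequence of orthogonal projections, then $(a_n)\mapsto(P_na_n)$ has norm $\lessapprox1$ on $X$ and on $Y$. So does restriction to an interval of values of $n$.
\item[(iii)] If $Q_n$ are orthogonal projections with $\sum_n\|Q_ng\|^2\lessapprox\|g\|^2$, then $(a_n)\mapsto(Q_na_n)$ has norm $\lessapprox1$ from $X$ to $\ell^2$ and from $\ell^2$ to $Y$.
\item[(iv)] For scalar sequences, $\|(a_na'_n)\|_X\lessapprox\|a\|_X\|a'\|_X$. The sequences $\sum_{n'<n}b_{n'}$ and $\sum_{n'\le n}b_{n'}$ have $X$ norm at most $2\|b\|_Y$.
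\end{enumerate}
\end{lemma}

\begin{proof}
Each $n$ lies in $O(L)$ intervals $J$. With Cauchy--Schwarz, this gives (i) and the first half of (iii). The second half of (iii) is its dual.

For (ii), write $P_n=\sum_{J\ni n}\Delta_J$. Here $\Delta_J=P_1$ for the largest $J$, and otherwise $\Delta_J=P_{\min J}-P_{\min\hat J}$, with $\hat J$ the parent of $J$. For $J$ of a given length these are mutually orthogonal projections. In the sum $P_na_n=\sum_{J,J'\ni n}\Delta_{J'}a_J$, assign each term to the smaller of $J$ and $J'$. Each interval receives $O(L)$ terms, and $\sum_{J,J'}\|\Delta_{J'}a_J\|^2\lesssim L\sum_J\|a_J\|^2$. This proves (ii) for $X$, and $Y$ follows by duality.

The same assignment proves the product estimate in (iv). For the first partial sum, take $a_J$ to be the sum of $b$ over the left sibling of $J$ when $J$ is a right child, and $0$ otherwise. The second partial sum differs from the first by $b$.
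\end{proof}

We can now state the main estimate. Let $b\in\{0,1\}$. List $\{1,\dots,k\}\setminus\{b\}$ as $i_1<\dots<i_{q-1}$, and put $i_0:=0$, $i_q:=b$. Write $z_j:=v_{i_j}$ for $0\le j\le q$ and $g_j:=f_{i_j}$ for $0<j<q$. Define
$$\Lambda^b_n(u,w):=\sum_{I\in\D_n}\int_I\int u(x)\prod_{j=1}^{q-1}g_j^I(x+z_j\cdot t)\;w^I(x+z_q\cdot t)\,K_n(t)\,dt\,dx.$$
Thus $\Lambda^1_n(u,f_1)=\int uU_n$ and $\Lambda^0_n(u,w)=\int uwU_n$. Call $\tilde u$ a \emph{$\delta$-tail of $u$ at scale $n$} if, on each $I\in\D_n$, it is obtained by deleting some terms from the Fourier series of $u$, including all those with $|\hat u_I(\xi)|>\delta\|u\|_{2,I}$.

\begin{proposition}[Main estimate]\label{key}
Let $C_0\ge1$ be fixed, and let $C_1$ be sufficiently large depending on $C_0$. Let $b\in\{0,1\}$ and $\eps_n\in[-1,1]$, and let $u,w$ be sequences in $L^2(\R)$. Then there are $M^{-C_0}$-tails $\tilde u_n$ of $u_n$ at scale $n$ such that
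$$\Big|\sum_{n=1}^N\eps_n\Lambda^b_n(u_n-\tilde u_n,w_n)\Big|\lessapprox\|u\|_X\|w\|_X.$$
\end{proposition}

Granting this for now, we prove \eqref{goal}. The exponents written $O(1)$ in powers of $M$ in the rest of this section do not depend on $C_0$ or $C_1$.

Rescale the $q+1$ functions in $\Lambda^b_n(u,w)$ from $I$ to functions $F_0,\dots,F_q$ on $\T$. The contribution of $I$ is then
\begin{equation}\label{torus}
|I|\sum_{\eta\in\Z^d}m_n(\eta/\lambda_n)\int_{\T^{1+d}}\prod_{j=0}^qF_j(x+z_j\cdot t)\,e(-\eta\cdot t)\,dx\,dt,
\end{equation}
as one checks on characters. The sum has $M^{O(1)}$ nonzero terms. So if $\|u\|_{2,I}\le\alpha$ and $\|\hat u_I\|_\infty\le\delta\alpha$, Lemma \ref{control} gives
\begin{equation}\label{small}
\Big|\int_IuU_n\Big|\lesssim M^{O(1)}\delta^c\,|I|\,\alpha\,\|f_1\|_{2,I}.
\end{equation}

For $\nu=1$, apply Proposition \ref{key} with $b=1$ to the constant sequences $u_n=u$ and $w_n=f_1$. If $C_0$ is large, \eqref{small} shows that the tails contribute $O(\|u\|_2\|f_1\|_2)$. Hence $Z_1\lessapprox\|f_1\|_2^2$.

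For $\nu\ge2$ we use induction, in the manner of M.~Riesz's argument for even exponents. Put $G_n:=\sum_{n'\le n}\eps_{n'}U_{n'}$. Then
$$\int G_N^{2\nu}=\sum_{a=0}^{2\nu-1}\sum_{n=1}^N\eps_n\int G_n^aG_{n-1}^{2\nu-1-a}U_n.$$
Fix $a$ and write $G_n^aG_{n-1}^{2\nu-1-a}=u_nw_n$, where $u_n$ consists of the first $\nu$ factors and $w_n$ of the other $\nu-1$. By Lemma \ref{seq}(iv), and Khintchine's inequality applied to the intervals $J$ of each length,
$$\|u\|_X^2\lessapprox\int\|(\eps_nU_n(x))_n\|_Y^{2\nu}\,dx\lessapprox Z_\nu.$$
Likewise $\|w\|_X^2\lessapprox Z_{\nu-1}$. We claim that, for $C_0$ large, every $M^{-C_0}$-tail of $u_n$ at scale $n$ obeys
\begin{equation}\label{tail}
\|\tilde u_n\|_2\lesssim N^{-\nu}\|f_1\|_2.
\end{equation}
Since $\|w_n\|_2\lesssim N^{\nu-1}\|f_1\|_2$, Proposition \ref{key} with $b=0$ then gives $Z_\nu\lessapprox(Z_\nu Z_{\nu-1})^{1/2}+\|f_1\|_2^2$. As $Z_\nu$ is finite, this closes the induction.

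To prove \eqref{tail}, let $\alpha(x):=\sum_{n'\le n}\|f_1\|_{2,I_{n'}(x)}$. This function is constant on each interval of $\D_n$, and satisfies $\alpha\le N$ and $\|\alpha\|_2\le N\|f_1\|_2$. Call a function \emph{$W$-simple} if on each $I\in\D_n$ it has the form $\sum_\xi c_\xi e(\xi x)$, with arbitrary real frequencies and $\sum|c_\xi|\le W\alpha$. Call $F$ \emph{approximable} if, for each $0<\gamma<1$, it lies within $\gamma\|f_1\|_2$ in $L^2$ of an $(M/\gamma)^{O(1)}$-simple function $F'$.

Each $U_{n'}$ with $n'\le n$ is approximable. Indeed, on each $I\in\D_{n'}$ keep the Fourier coefficients exceeding $\delta\|f_1\|_{2,I}$, and apply \eqref{small} with $u$ the conjugate of what is left. Hence $G_n$ and $G_{n-1}$ are approximable. They are also $O(N)$. The identity $FG-F'G'=(F-F')G+F'(G-G')$, with $G'$ chosen after $F'$, now shows that $u_n$ is approximable. Write $u_n=u'+u''$, where $u'$ is $M^{O(1)}$-simple and $\|u''\|_2\le N^{-\nu}\|f_1\|_2$.

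For real $\xi$, the Fourier coefficient of $e(\xi x)$ on $I$ at $\xi'$ is
\begin{equation}\label{sinc}
O\big((1+|I||\xi-\xi'|)^{-1}\big).
\end{equation}
These coefficients are bounded in $\ell^{4/3}$, while those of $\tilde u_n$ have $\ell^4$ norm at most $M^{-C_0/2}\|u_n\|_{2,I}$. Therefore
$$\|\tilde u_n\|_2^2=\langle\tilde u_n,u'+u''\rangle\lesssim M^{O(1)-C_0/2}\|u_n\|_2\|\alpha\|_2+\|\tilde u_n\|_2\|u''\|_2.$$
Since $\|u_n\|_2\lesssim N^\nu\|f_1\|_2$, this gives \eqref{tail}. The next two sections prove Proposition \ref{key}.

\section{Organising the frequencies into trees}

In this section and the next, spatial intervals belong to $\D_1\cup\dots\cup\D_N$.

\begin{definition}[Frequency system]\label{sys}
Let $M\le D\le B^{1/20}$. A \emph{frequency system} $\mathbf F$ of size $D$, in $\R$ or in $\R^d$, assigns to each interval $I$ a set $F(I)$ of at most $D$ points, with $F(I)\subset F(I')$ whenever $I'\subset I$. Let $\Omega(I)$ be the union of the open balls of radius $D^4/|I|$ about these points. A \emph{tile over $I$} is a pair $(I,\omega)$, where $\omega$ is a connected component of $\Omega(I)$. Its \emph{level} is $\lfloor\log_2\#(F(I)\cap\omega)\rfloor$.
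\end{definition}

There are $O(L)$ levels, and $\operatorname{diam}\omega\le2D^5/|I|$. If $I'\subset I$, the tile $(I,\omega)$ has a unique \emph{successor} $(I',\omega')$ with $\omega\subset\omega'$, and the level of the successor is no smaller. Two tiles of the same level over $I$ cannot have a common successor of that level, since their point counts would add. Consequently the predecessors of a tile which share its level form a chain. We call the earliest of them its \emph{root}.

A \emph{tree} $T$ is the set of tiles with a given root $(I_T,\omega_T)$. Equivalently, it is the set of successors of that root which have the same level. We choose a frequency $\xi_T\in F(I_T)\cap\omega_T$ for each tree. If $(I,\omega)\in T$, then $\omega$ contains the ball of radius $D^4/|I|$ about $\xi_T$. We say that $T$ is \emph{active} at $(x,n)$ if it has a tile over $I_n(x)$. For fixed $x$, this happens on an interval of values of $n$.

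\begin{lemma}[Counting]\label{count}
Fix $x$ and a frequency $\zeta$. The tiles $(I_n(x),\omega)$ with $\zeta\in\omega$ lie in $O(L)$ trees. For all but $O(L)$ of these tiles, the tree $T$ containing the tile satisfies $|\zeta-\xi_T|\le1/\lambda_n$.
\end{lemma}

\begin{proof}
These tiles are successors of one another, so those of a given level lie in a single tree $T$. Except for the first tile of each level, $\zeta$ and $\xi_T$ already lie in a common component at scale $n-1$. That component has diameter at most $2D^5/\lambda_{n-1}\le1/\lambda_n$.
\end{proof}

We first use this structure in the $x$ variable, so let the system lie in $\R$. For a tile $P=(I,\omega)$ in a tree $S$, let $V_P$ be the span of the functions $e(\xi x)1_I$ with $\xi\in\omega\cap|I|^{-1}\Z$. Put
$$e_P:=|I|^{-1/2}e(\xi_Sx)1_I,\qquad V_P^0:=\{g\in V_P:g\perp e_P\}.$$
Let $\Pi_n$ and $Q_n$ be the orthogonal projections of $L^2(\R)$ onto $\bigoplus V_P$ and $\bigoplus V_P^0$, where $P$ runs through the tiles over intervals of $\D_n$. Let $E_{S,n}$ be the projection onto the span of the $e_P$ for those tiles which also lie in $S$. All these operators act on each $L^2(I)$, $I\in\D_n$, separately.

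\begin{lemma}[Almost orthogonality]\label{orth}\leavevmode
\begin{enumerate}
\item[(i)] We have $\sum_n\|Q_ng\|_2^2\lessapprox\|g\|_2^2$.
\item[(ii)] The maps $(g_n)\mapsto(E_{S,n}g_n)_{S,n}$ and $(g_{S,n})\mapsto(\sum_SE_{S,n}g_{S,n})_n$, between sequences in $L^2(\R)$ and sequences in $\bigoplus_SL^2(\R)$, have norm $\lessapprox1$ in each of $X$, $Y$ and $\ell^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the cost of a factor $O(L)$, we may discard all tiles except those of one level.

For (i), let $n<n'$, and let $g\in V_P^0$, where $P\in S$ lies over $I\in\D_n$. The derivative of $e(-\xi_Sx)g$ has $L^2(I)$ norm $O(D^5\|g\|_2/\lambda_n)$. By Poincar\'e's inequality, $g$ is within $O(D^5\|g\|_2/B)$ of a function which is a constant multiple of $e(\xi_Sx)$ on each $I'\in\D_{n'}$ inside $I$. Consider a tile $P'=(I',\omega')$. If $\xi_S\in\omega'$, then $P'\in S$, so $e(\xi_Sx)1_{I'}\perp V^0_{P'}$. Otherwise $\omega'$ avoids the ball of radius $D^4/|I'|$ about $\xi_S$. By \eqref{sinc}, we conclude that $\|Q_{n'}g\|_2\lesssim D^{-2}\|g\|_2$. There are at most $D$ tiles over $I$, so $\|Q_{n'}Q_n\|\lesssim1/D\le1/N$. Hence $\|\sum_nQ_ng_n\|_2^2\lesssim\sum_n\|g_n\|_2^2$, which is dual to (i).

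For (ii), partition $I_S$ as follows. Start from $I_S$, and split an interval of $\D_n$ into its subintervals in $\D_{n+1}$ whenever at least one of them carries a tile of $S$. Let $W_S$ consist of the functions supported on $I_S$ which are constant multiples of $e(\xi_Sx)$ on each cell of the partition. This space contains the range of every $E_{S,n}$.

Let $S\ne S'$, and let $I'$ be a cell for $S'$ which is contained in a cell for $S$. Then some interval $I\subset I_S\cap I_{S'}$ with $|I|=|I'|$ carries a tile of one of the two trees. If $I'$ equals $I_S$ or $I_{S'}$, we take $I=I'$. Otherwise the parent of $I'$ lies in $I_S\cap I_{S'}$ and was split for $S'$, and we take a child which caused the split. The component of this tile cannot contain both $\xi_S$ and $\xi_{S'}$, for the tile would then belong to both trees. Thus $|\xi_S-\xi_{S'}|\ge D^4/|I'|$.

It follows that $|\langle g_S,g_{S'}\rangle|\le D^{-4}\int|g_S||g_{S'}|$ for $g_S\in W_S$ and $g_{S'}\in W_{S'}$. Each $x$ lies in $I_S$ for at most $ND$ trees $S$, so $\|\sum_Sg_S\|_2^2\lesssim\sum_S\|g_S\|_2^2$. By duality, the projections $P_S$ onto $W_S$ satisfy $\sum_S\|P_Sg\|_2^2\lesssim\|g\|_2^2$. Now
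$$E_{S,n}g=1_{\{x:\,S\text{ is active at }(x,n)\}}\;e(\xi_S\,\cdot)\,\mathbb E_n\big(e(-\xi_S\,\cdot)P_Sg\big),$$
where $\mathbb E_n$ averages over the intervals of $\D_n$. Two applications of Lemma \ref{seq}(ii) bound the first map on $X$ and $Y$, and the bound on $\ell^2$ is clear. The second map is the adjoint of the first.
\end{proof}

We turn to the $\eta$ variable. Let $\mu\ge d$ be a fixed integer. The norm $\|\cdot\|_{n,\mu}$ is translation invariant, and functions with disjoint supports are orthogonal for it. Moreover
\begin{equation}\label{shift}
\|h(\cdot+\zeta)-h\|_{n,\mu}\lesssim\min(1,\ell_n|\zeta|)\,\|h\|_{n,\mu+1}.
\end{equation}
Suppose that the points $\eta_a$ are $1/\ell_n$-separated and that $|\eta'_a-\eta_a|\le1/\lambda_n$. The local embedding $H^d\subset C^{1/2}$ gives
\begin{equation}\label{sample}
\sum_a|h(\eta_a)|^2\lesssim\|h\|_{n,\mu}^2,\qquad\sum_a|h(\eta_a)-h(\eta'_a)|^2\lesssim M^{-1}\|h\|_{n,\mu}^2.
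\end{equation}

\begin{definition}[Tree norm]
Let $\mathbf F$ be a frequency system in $\R^d$, and let $x\in\R$. Let $h=(h_n)$ be a sequence of functions on $\R^d$, with $h_n$ vanishing outside $\Omega(I_n(x))$. A \emph{representation} of $h$ is a decomposition
$$h_n=\sum_Ta_{T,n}\,m_n(\cdot-\xi_T)+\theta_n,$$
where the scalars $a_{T,n}$ vanish unless $T$ is active at $(x,n)$. Put $b_{T,n}:=h_n(\xi_T)$ if $T$ is active at $(x,n)$, and $b_{T,n}:=0$ otherwise. Define
$$\|h\|_{\mathbf F,x,\mu}^2:=\inf\Big(\sum_T\|a_T\|_X^2+\sum_n\|\theta_n\|_{n,\mu}^2\Big)+\sum_T\|b_T\|_Y^2,$$
where the infimum is over representations. For a sequence $\Phi=(\Phi_n(x,\eta))$, put $\|\Phi\|_{\mathbf F,\mu}^2:=\int\|\Phi(x,\cdot)\|^2_{\mathbf F,x,\mu}\,dx$.
\end{definition}

By \eqref{mn}, the functions $m_n(\cdot-\xi_T)$ for active $T$ have disjoint supports, and $b_{T,n}=\theta_n(\xi_T)$ for these $T$. Lemma \ref{seq}(i) and \eqref{sample} give the crude bounds
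\begin{equation}\label{crude}
\sup_n\|h_n\|_{n,\mu}\lessapprox\|h\|_{\mathbf F,x,\mu}\lesssim N\sup_n\|h_n\|_{n,\mu}.
\end{equation}
The tree norm is a Hilbert norm. The next lemma says that it is nearly translation invariant, and that it controls the sum over scales at a point.

\begin{lemma}[Translation and evaluation]\label{trans}
Let $\|h\|_{\mathbf F,x,\mu}\le1$.
\begin{enumerate}
\item[(i)] Let $\mathbf F'$ be a second system, let $\tau\in\R^d$, and let $J_0$ be an interval of indices with $\Omega(I_n(x))-\tau\subset\Omega'(I_n(x))$ for $n\in J_0$. Then $h'_n:=1_{J_0}(n)h_n(\cdot+\tau)$ satisfies $\|h'\|_{\mathbf F',x,\mu}\lessapprox1$.
\item[(ii)] We have $\|(h_n(0))_n\|_Y\lessapprox1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an optimal representation $(a,\theta)$ of $h$. Say that trees $T$ of $\mathbf F$ and $T'$ of $\mathbf F'$ are \emph{matched at $n$} if $n\in J_0$, both are active at $(x,n)$, and $|\xi_T-\tau-\xi_{T'}|\le1/\lambda_n$. For each $n$ this is a partial matching, because active frequencies are well separated. For each pair $T,T'$ it holds on an interval of values of $n$, because $1/\lambda_n$ increases. Applying Lemma \ref{count} to $\xi_T-\tau$ in $\mathbf F'$, and to $\xi_{T'}+\tau$ in $\mathbf F$, we find:
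\begin{enumerate}
\item[(a)] each tree of either system is matched to $O(L)$ trees in all;
\item[(b)] each $T$ is active and unmatched for only $O(L)$ values of $n\in J_0$;
\item[(c)] each $T'$ is active and unmatched, with $h'_n(\xi_{T'})\ne0$, for only $O(L)$ values of $n$.
\end{enumerate}

Put $a'_{T',n}:=a_{T,n}$ if $T'$ is matched to $T$ at $n$, and $a'_{T',n}:=0$ if it is unmatched. By (a) and Lemma \ref{seq}(ii), $\sum_{T'}\|a'_{T'}\|_X^2\lessapprox1$. For $n\in J_0$, \eqref{shift} shows that the corresponding remainder satisfies
$$\|\theta'_n\|_{n,\mu}^2\lesssim\|\theta_n\|_{n,\mu}^2+\sum_{T\text{ unmatched at }n}|a_{T,n}|^2+M^{-2}\sum_T|a_{T,n}|^2.$$
By (b) and Lemma \ref{seq}(i), $\sum_n\|\theta'_n\|_{n,\mu}^2\lessapprox1$.

It remains to bound $b'$, which we split into its matched and unmatched entries. A matched entry $b'_{T',n}$ equals $b_{T,n}$ plus an error. By \eqref{sample} and \eqref{crude}, the errors have total squared $Y$ norm $\lessapprox N^2/M$. The main terms are bounded using (a) and Lemma \ref{seq}(ii). By (c) and Lemma \ref{seq}(i), the unmatched entries have total squared $Y$ norm
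$$\lessapprox\sum_n\sum_{T'\text{ active}}|\theta'_n(\xi_{T'})|^2\lesssim\sum_n\|\theta'_n\|_{n,\mu}^2.$$
This proves (i).

For (ii), consider for each $T$ the interval of $n$ at which $T$ is active and $|\xi_T|\le1/\lambda_n$. On it, $h_n(0)=b_{T,n}+O(M^{-1/2}\|h_n\|_{n,\mu})$. These intervals are disjoint. By Lemma \ref{count}, only $O(L)$ of them are nonempty, and $h_n(0)\ne0$ for only $O(L)$ values of $n$ outside them. The claim follows from Lemma \ref{seq}(i), (ii) and \eqref{crude}.
\end{proof}

\section{Applying the shears}

Fix $z\in\R^d$ with $|z|\lesssim1$, and write $\tau_\xi h:=h(\cdot+\xi z)$. The \emph{shear} $\sigma_n=\sigma_n^z$ acts on functions of $(x,\eta)$ by
$$\sigma_n\big(e(\xi x)1_I(x)\,h(\eta)\big):=e(\xi x)1_I(x)\,\tau_\xi h(\eta)\qquad(I\in\D_n,\ \xi\in\lambda_n^{-1}\Z).$$
It is unitary for the norm $(\int\|\Phi_n(x,\cdot)\|_{n,\mu}^2\,dx)^{1/2}$, which we also denote by $\|\Phi_n\|_{n,\mu}$.

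\begin{proposition}[Shear estimate]\label{shear}
Let $\mathbf F$ be a system in $\R^d$ of size $D_{\mathbf F}$. Let $\mathbf G$ be a system in $\R$ of size $D$, with projections $\Pi_n$ acting in $x$. Suppose that $D':=(1+|z|)D_{\mathbf F}D\le B^{1/20}$, and let $\mathbf F'$ be the system of size $D'$ given by $F'(I):=\{\eta-\xi z:\eta\in F(I),\ \xi\in G(I)\}$. Then
$$\|(\sigma_n\Pi_n\Phi_n)_n\|_{\mathbf F',\mu}\lessapprox\|\Phi\|_{\mathbf F,\mu+1}.$$
\end{proposition}

\begin{proof}
Normalise $\|\Phi\|_{\mathbf F,\mu+1}=1$. Let $Q_n$ and $E_{S,n}$ be the operators attached to $\mathbf G$. We first show that
\begin{equation}\label{split}
\sigma_n\Pi_n\Phi_n=\sum_S\tau_{\xi_S}E_{S,n}\Phi_n+Q_n\sigma_nQ_n\Phi_n+\mathcal E_n,
\end{equation}
where $\|\mathcal E_n\|_{n,\mu}\lesssim M^{-1/2}\|\Phi_n\|_{n,\mu+1}$.

Let $P\in S$ be a tile over $I\in\D_n$, and let $\tilde e_P$ be the normalised projection of $e_P$ onto $V_P$. Then $V_P=\C\tilde e_P\oplus V_P^0$, and $\|\tilde e_P-e_P\|_2\lesssim D^{-2}$ by \eqref{sinc}. Write $\tilde e_P=\sum_\xi c_\xi e_\xi$, with $e_\xi:=|I|^{-1/2}e(\xi x)1_I$. By \eqref{sinc} again,
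\begin{equation}\label{moment}
\sum_\xi|c_\xi|^2\min(1,\ell_n|\xi-\xi_S|)^2\lesssim M^{-1}.
\end{equation}
Together with \eqref{shift}, this gives
$$\|\sigma_n(\tilde e_P\otimes h)-\tilde e_P\otimes\tau_{\xi_S}h\|_{n,\mu}\lesssim M^{-1/2}\|h\|_{n,\mu+1}.$$
Next suppose that $\Psi=\sum_\xi e_\xi\otimes h_\xi$ lies in $V_P^0$ as a function of $x$, so that $\sum_\xi\overline{c_\xi}h_\xi=0$. The component of $\sigma_n\Psi$ along $\tilde e_P$ is then $\sum_\xi\overline{c_\xi}(\tau_\xi-\tau_{\xi_S})h_\xi$. By \eqref{moment} and Cauchy--Schwarz, it has norm $O(M^{-1/2}\|\Psi\|_{n,\mu+1})$. Both kinds of error lie in $V_P$ as functions of $x$, so they are orthogonal for different $P$. Finally, replacing each $\tilde e_P$ by $e_P$ costs $O(D\cdot D^{-2})=O(1/M)$ in operator norm. This proves \eqref{split}.

For $x\in I\in\D_n$, every term of \eqref{split} vanishes when $\eta\notin\Omega'(I)$. By \eqref{crude}, $\|\mathcal E\|_{\mathbf F',\mu}\lessapprox NM^{-1/2}\le1$.

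For the other terms, note that the set of trees active at $(x,n)$ depends only on $I_n(x)$. So if we apply to $\Phi_n$ an operator in $x$ which acts on each $L^2(I)$, $I\in\D_n$, separately, we obtain a representation of the result by applying that operator to $a_{T,n}$ and $\theta_n$. The functions $b_{T,n}$ transform in the same way.

Put $\Psi^S_n:=E_{S,n}\Phi_n$. By the preceding remark and Lemma \ref{orth}(ii), $\sum_S\|\Psi^S\|_{\mathbf F,\mu}^2\lessapprox1$. For each $S$ and $x$, apply Lemma \ref{trans}(i) with $\tau=\xi_Sz$, and with $J_0$ the set of $n$ at which $S$ is active. This gives $\sum_S\|\tau_{\xi_S}\Psi^S\|_{\mathbf F',\mu}^2\lessapprox1$. The first term on the right of \eqref{split} equals $\sum_SE_{S,n}\tau_{\xi_S}\Psi_n^S$. A second application of Lemma \ref{orth}(ii) shows that it has norm $\lessapprox1$.

Lastly, let $\Theta_n:=Q_n\sigma_nQ_n\Phi_n$. By Lemmas \ref{orth}(i) and \ref{seq}(iii),
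$$\sum_n\|\Theta_n\|_{n,\mu}^2\le\sum_n\|Q_n\Phi_n\|_{n,\mu}^2\lesssim\sum_{T,n}\|Q_na_{T,n}\|_2^2+\sum_n\|\theta_n\|_{n,\mu}^2\lessapprox1.$$
We represent $\Theta$ with $a'=0$. Each of its functions $b'_{T',n}$ lies in the range of $Q_n$. So the same two lemmas and \eqref{sample} give
$$\sum_{T'}\|b'_{T'}\|_Y^2\lessapprox\sum_{T',n}\|b'_{T',n}\|_2^2\lesssim\sum_n\|\Theta_n\|_{n,\mu}^2\lessapprox1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Absorb $\eps_n$ into $m_n$, and normalise $\|u\|_X=\|w\|_X=1$. Put $g_q:=1$, and let $\sigma_{j,n}$ be the shear with $z=z_j-z_{j+1}$. For $0\le j\le q$ define
$$\mathcal L_{j,n}(\Phi):=\int w_n(x)\,\big(g_q\sigma_{q-1,n}\cdots g_{j+1}\sigma_{j,n}\Phi\big)(x,0)\,dx,$$
where the product of operators is empty if $j=q$. For $j<q$, the contribution of $I\in\D_n$ to this integral is
\begin{equation}\label{torus2}
|I|\sum_{\eta\in\Z^d}\int_{\T^{1+d}}F_{j,\eta}(x+z_j\cdot t)\prod_{i=j+1}^qF_i(x+z_i\cdot t)\,e(-\eta\cdot t)\,dx\,dt.
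\end{equation}
Here $F_{j,\eta},F_{j+1},\dots,F_q$ are the rescalings of $\Phi(\cdot,\eta/\lambda_n),g_{j+1},\dots,g_{q-1},w_n$ from $I$ to $\T$. Indeed, suppose that $\Phi=e(\xi_jx)h(\eta)$ and that the other functions are characters with frequencies $\xi_{j+1},\dots,\xi_q$. Then both expressions equal $|I|\,h(\sum\xi_iz_i)$ if $\sum\xi_i=0$, and both vanish otherwise. In particular, $\mathcal L_{0,n}(u_n\otimes m_n)=\Lambda_n^b(u_n,w_n)$ by \eqref{torus}.

We construct sequences $\Phi^j$, and systems $\mathbf F_j$ of size $D_j=M^{O(1)}$, with
\begin{equation}\label{induct}
\|\Phi^j\|_{\mathbf F_j,\,d+q-j}\lessapprox1.
\end{equation}
Begin with $\Phi^0_n:=u_n\otimes m_n$, $F_0(I):=\{0\}$ and $D_0:=M$. Then \eqref{induct} holds, using the representation with $\theta=0$.

Given $\Phi^j$ with $j<q$, put $\delta_j:=M^{-C_0}$ if $j=0$, and $\delta_j:=D_j^{-C_2}$ otherwise, where $C_2$ is a large constant. Regard $\Phi_n^j$ as a function of $x$ with values in the Hilbert space normed by $\|\cdot\|_{n,d}$. Call $\xi\in\lambda_n^{-1}\Z$ \emph{large on $I\in\D_n$} if the corresponding Fourier coefficient has norm greater than $\delta_j\|\Phi_n^j\|_{2,I}$. (When $j=0$, use $u_n$ here in place of $\Phi^0_n$.) Let $G_j(I)$ be the set of frequencies which are large on some interval containing $I$. By Parseval's identity, this defines a system of size $M\delta_j^{-2}$. Let $\Pi_{j,n}$ be its projections, and set
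$$\Phi_n^{j+1}:=g_{j+1}\,\sigma_{j,n}\Pi_{j,n}\Phi_n^j.$$
Multiplication by $g_{j+1}$ is a contraction in the tree norm. So Proposition \ref{shear} supplies $\mathbf F_{j+1}$ and proves \eqref{induct} for $j+1$. None of the sizes depends on $B$, so they are all at most $B^{1/20}$ once $C_1$ is large.

By construction,
$$\mathcal L_{j,n}(\Phi_n^j)=\mathcal L_{j+1,n}(\Phi_n^{j+1})+\mathcal L_{j,n}\big((1-\Pi_{j,n})\Phi_n^j\big).$$
For $j=0$, the last term is $\Lambda^b_n(\tilde u_n,w_n)$, where $\tilde u_n:=(1-\Pi_{0,n})u_n$ is an $M^{-C_0}$-tail.

For $0<j<q$, we estimate the last term using \eqref{torus2}. There are $D_j^{O(1)}$ values of $\eta$ to consider. For each of them,
$$\|F_{j,\eta}\|_2\lesssim\|\Phi_n^j\|_{2,I},\qquad\|\hat F_{j,\eta}\|_\infty\lesssim\delta_j\|\Phi_n^j\|_{2,I}.$$
Apply Lemma \ref{control} with $a=i_j$. If $i_j\le l$, let $\mathcal G$ consist of those indices among $i_j,\dots,i_q$ which are at most $l$. If $i_j>l$, let $\mathcal G=\{i_j,b\}$; the two squares are independent because $v_{i_j}\ne v_b$. In either case the remaining indices exceed $l$, and they form $\mathcal W$. Summing over $I$ by Cauchy--Schwarz, we bound the term by
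$$O\big(D_j^{O(1)}A\,\delta_j^c\,\|\Phi_n^j\|_{n,d}\|w_n\|_2\big).$$
This is $\lessapprox1/N$ if $C_2$ is large. Consequently
$$\Big|\sum_n\Lambda_n^b(u_n-\tilde u_n,w_n)\Big|\lessapprox1+\Big|\sum_n\int w_n(x)\Phi_n^q(x,0)\,dx\Big|.$$
By \eqref{induct} and Lemma \ref{trans}(ii), the sequence $(\Phi_n^q(\cdot,0))_n$ has $Y$ norm $\lessapprox1$. Pairing it with $w$ completes the proof.
\end{proof}

This establishes Theorems \ref{main} and \ref{hk}. In the periodic case one set of frequencies serves for all positions and scales, and no trees are needed.

\begin{proof}[Proof of Theorem \ref{per}]
By taking Fej\'er means we may assume that the $f_i$ are trigonometric polynomials. Up to an error which is $O(1)$ in $L^1$, the truncated kernel equals $(e^{-t^2/R^2}-e^{-t^2/r^2})/t$. The multiplier of this kernel has total variation $O(1)$ and vanishes at infinity. So it suffices to treat the multipliers $1_{\eta\ge\theta}$, uniformly in $\theta$.

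Let $\sigma$ map $e(\xi x)h(\eta)$ to $e(\xi x)h(\eta+\xi)$ for $\xi\in\Z$. The function to be estimated is
$$\big(\sigma f_1\sigma f_2\cdots\sigma f_k\,1_{\eta\ge\theta}\big)(x,0).$$
Let $\|h\|_V$ be the sum of $\sup|h|$ and the $2$-variation of $h$, and let $\|\Phi\|$ denote the norm of $L^2(\T;V)$. Say that $\Phi$ has \emph{size} $D\ge2$ if it has at most $D$ Fourier modes in $x$, and these are right-continuous step functions of $\eta$ whose jumps lie in a common set of at most $D$ points.

On such step functions, consider the Hilbert norm
$$\|h\|_*^2:=|h(-\infty)|^2+\sum_J|\Delta_Jh|^2,$$
where $\Delta_Jh$ is the sum of a dyadic block $J$ of consecutive jumps. Each of $\|h\|_*$ and $\|h\|_V$ is at most $O(\log^{1/2}D)$ times the other. By Plancherel's theorem, $\|\Phi\|$ is therefore within a factor $O(\log D)$ of $(\sum_\xi\|\hat\Phi(\xi,\cdot)\|_V^2)^{1/2}$. The shear preserves this last quantity. Hence $\sigma\Phi$ has size $D^2$, and $\|\sigma\Phi\|\lesssim(\log D)^2\|\Phi\|$.

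Next, $\sup_x\|\Phi(x,\cdot)\|_V\le D\|\Phi\|$. For each $m\ge0$, keeping the large Fourier coefficients of $f_i$ gives a function $f_{i,m}$ with $(2^mAD)^{O(1)}$ modes and $\|f_i-f_{i,m}\|_2\le2^{-m}/D$. Since $|f_i|\le1$, the $m$th term of
$$f_i\Phi=f_{i,0}\Phi+\sum_{m\ge1}(f_{i,m}-f_{i,m-1})\Phi$$
has norm $O(2^{-m}\|\Phi\|)$ and size $(2^mAD)^{O(1)}$. Applying these two steps $k$ times, we obtain the bound
$$\sum_{m_1,\dots,m_k\ge0}2^{-m_1-\dots-m_k}\log^{2k}(2^{m_1+\dots+m_k}A)\lesssim\log^{2k}A.\qedhere$$
\end{proof}

\begin{remark}\label{end}
Proposition \ref{shear} makes no use of the independence of the squares. That hypothesis enters only through Lemma \ref{control}, which allows us to discard small Fourier coefficients. For $H_{k,r,R}$ with $k\ge3$ and arbitrary inputs, this step is false: the chirps $e^{iax^2}$ have small Fourier coefficients on long intervals, yet they can contribute fully. To go further one would need a version of the tree norm which is nearly invariant under multiplication by nilsequences, and we have not constructed one. We also do not know whether the factor $(\log\log\frac Rr)^C$ can be removed from Theorem \ref{main}.
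\end{remark}

\end{document}
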